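\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\CC{{\mathcal C}}
\def\CH{{\mathcal H}}
\def\CP{{\mathcal P}}
\def\CQ{{\mathcal Q}}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Sharp incidence bounds for complex algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $m$ points and $n$ algebraic curves of degree at most $d$ in $\C^2$, with at most $M$ curves through any two of the points, have $O(d^{2/3}M^{1/3}m^{2/3}n^{2/3}+Mm+n)$ incidences.
This removes the Cartesian product assumption from a theorem of Solymosi and de Zeeuw and gives the optimal dependence on $d$ and $M$.
More generally, we obtain the Pach-Sharir bound in $\C^2$ without the $\varepsilon$ in the theorem of Sheffer, Szab\'o, and Zahl, as well as its analogue for hypersurfaces in $\C^D$.
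The bounds follow from a partitioning theorem for finite sets in complex space, which we prove by applying Forster's scaling theorem to vectors of monomials.
\end{abstract}

\section{Introduction}

Over the real numbers, incidences between points and curves are governed by the theorem of Szemer\'edi and Trotter \cite{SzT} and its generalization by Pach and Sharir \cite{PS}.
The latter says that if $m$ points and $n$ curves of bounded degree in $\R^2$ have the property that any $s$ of the points lie on a bounded number of the curves, then the number of incidences is
\begin{equation}\label{eq:PS}
O\left(m^{\frac{s}{2s-1}}n^{\frac{2s-2}{2s-1}}+m+n\right).
\end{equation}
The usual proofs cut the plane into cells along curves, and a complex curve does not disconnect $\C^2$.
T\'oth \cite{To} and Zahl \cite{Za} nevertheless established the complex bound for lines, and Solymosi and Tao \cite{ST} and Zahl \cite{Za} treated curves under smoothness and transversality conditions.
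Sheffer, Szab\'o, and Zahl \cite{SSZ} removed these conditions at the cost of a factor $m^\varepsilon$.

Solymosi and de Zeeuw \cite{SdZ} avoided this loss for point sets $A\times B$ with $A,B\subset\C$ and $|A|=|B|$.
For curves of degree at most $d$, with at most $M$ curves through any two points, their bound is
\begin{equation}\label{eq:SdZ}
O\left(d^{4/3}M^{1/3}m^{2/3}n^{2/3}+M(\log M+\log d)m+d^4n\right).
\end{equation}
Recently, Lewko \cite{Lew} and Miao and Xie \cite{MX} found algebraic proofs of the Szemer\'edi-Trotter theorem, which work in any field (with an extra term in positive characteristic).
Le \cite{Le} extended Lewko's method to curves from a two-parameter algebraic family of complexity $t$, with constants of order $t^{11}$ or $t^{13}$, depending on the formulation.
Curves that merely satisfy a condition on the number of curves through two points need not belong to such a family with bounded $t$.

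Our main result requires no structure of the points and no parametrization of the curves, and it improves each of the three terms in \eqref{eq:SdZ}.

\begin{theorem}\label{thm:mainintro}
Let $\CP$ be a set of $m$ points in $\C^2$, and let $\CC$ be a set of $n$ algebraic curves of degree at most $d$.
If no two points of $\CP$ lie together on more than $M$ curves of $\CC$, then
$$|I(\CP,\CC)|=O\left(d^{2/3}M^{1/3}m^{2/3}n^{2/3}+Mm+n\right),$$
with an absolute implied constant.
\end{theorem}

Here $I(\CP,\CC)$ is the set of pairs $(p,C)\in\CP\times\CC$ with $p\in C$.
The curves may be singular, tangent, or reducible, and they may share components.
The dependence on all four parameters is optimal: Together with the K\H ov\'ari-S\'os-Tur\'an bound, Theorem \ref{thm:mainintro} gives the maximum number of incidences up to an absolute constant whenever $d\geq 2$ and $n\geq M\geq\max\{6,\log_2 d\}$ (Theorem \ref{thm:sharp}).
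We also prove \eqref{eq:PS} in $\C^2$ for every $s$ (Corollary \ref{cor:PS}), and the corresponding bound for hypersurfaces in $\C^D$ (Theorem \ref{thm:hyper}).
Two extensions remain open.
For $s\geq3$, Sharir and Zahl \cite{ShZ} improved on \eqref{eq:PS} for real algebraic curves, and we do not obtain their bound over $\C$.
Also, unlike \cite{Le,Lew,MX}, our argument says nothing in positive characteristic.

The main tool is a complex counterpart of the partitioning theorems of Matou\v sek \cite{Ma} and of Guth and Katz \cite{GK}.
Instead of cutting space, we represent each point by a vector of monomials, rescale these vectors using a theorem of Forster \cite{Fo} and Barthe \cite{Ba}, and group together points whose vectors are almost parallel.
The combination of scaling with a rank inequality comes from the work of Barak, Dvir, Wigderson, and Yehudayoff \cite{BDWY} on Sylvester-Gallai problems, and Dvir, Saraf, and Wigderson \cite{DSW} used Barthe's theorem to find clusters in locally correctable codes.
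To our knowledge, the application to monomials of high degree and the resulting partitions are new.

Section \ref{sec:warmup} shows the idea in the case of Cartesian products.
Section \ref{sec:tools} contains the tools, and Section \ref{sec:main} the partitioning theorems.
The incidence bounds are derived in Section \ref{sec:hyper} for hypersurfaces and in Section \ref{sec:curves} for curves.
Section \ref{sec:sharp} gives the matching construction, and Section \ref{sec:applications} two applications.

\section{Warmup: Cartesian products}\label{sec:warmup}

In the setting of \cite{SdZ} no partition is needed, and the term $Mm$ disappears.
The proof uses two facts from linear algebra, Lemmas \ref{lem:forster} and \ref{lem:rank} below.

\begin{theorem}\label{thm:warmup}
In Theorem \ref{thm:mainintro}, suppose that $\CP=A\times B$ with $A,B\subset\C$ and $|A|=|B|$. Then
$$|I(\CP,\CC)|\leq 12\,d^{2/3}M^{1/3}m^{2/3}n^{2/3}+n.$$
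\end{theorem}
\begin{proof}
Set $N:=|A|$ and $\rho:=(Mm^2/(dn))^{1/3}$, so that the claimed bound is $12dn\rho+n$.
If $\rho>N$ we are done, since a curve has at most $dN$ points in $A\times B$ by the Schwartz-Zippel lemma.
If $\rho<1$, then the inequality $x\leq1+\binom x2$ gives $|I(\CP,\CC)|\leq n+Mm^2\leq n+dn\rho$.
Otherwise, $k:=\lceil\rho\rceil$ satisfies $k\leq\min\{N,2\rho\}$.

Any $j$ of the vectors $(1,a,\ldots,a^{k-1})$ with $a\in A$ span a space of dimension $\min\{j,k\}\geq jk/N$.
By Lemma \ref{lem:forster}, a linear map and a rescaling turn them into unit vectors $u_a$ with $\sum_{a\in A}|\langle u_a,w\rangle|^2\leq2N/k$ for every unit vector $w$.
Construct $u'_b$ for $b\in B$ in the same way.
For $p=(a,b)$ set $u_p:=u_a\otimes u'_b$, and define $K(p,q):=|\langle u_p,u_q\rangle|^2$. Then
$$\sum_{p,q\in\CP}K(p,q)\leq m\cdot(2N/k)^2=4m^2/k^2.$$

Up to a scalar depending on $p$, the coordinates of $u_p$ are polynomials in $p$ of degree less than $2k$.
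On a curve $C\in\CC$ with equation $f=0$, such polynomials span a space of dimension at most $2dk$, because at most $d$ monomials of each degree are not divisible by the leading monomial of $f$.
So if $C$ contains $x\geq4dk$ points of $\CP$, Lemma \ref{lem:rank} gives
$$\sum_{\substack{p,q\in\CP\cap C\\p\neq q}}K(p,q)\geq\frac{x^2}{2dk}-x\geq x.$$
When we sum over these curves, each pair $(p,q)$ occurs at most $M$ times.
The other curves have fewer than $4dk$ incidences each. Hence
$$|I(\CP,\CC)|\leq4dkn+4Mm^2/k^2\leq12dn\rho.\qedhere$$
\end{proof}

\section{Definitions and tools}\label{sec:tools}

\subsection{Definitions}

Throughout, $D,s\geq2$ and $d,M\geq1$ are integers.
A \emph{hypersurface of degree at most $d$} is the zero set $Z(f)\subset\C^D$ of a polynomial with $\deg f\leq d$, where for convenience we allow $f=0$.
A \emph{curve} is a hypersurface in $\C^2$ with $f\neq0$.
Collections of hypersurfaces or curves may be multisets.
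In \cite{SdZ} a curve may also have isolated points, each adding one to its degree.
This case reduces to ours by replacing each isolated point with a line through it that contains no other point of $\CP$.

For a finite set $S\subset\C^D$, the \emph{Hilbert function} $h_S(k)$ is the dimension of the space of functions on $S$ given by polynomials of degree at most $k$.
If $v_k(p)$ denotes the vector of values at $p$ of all monomials of degree at most $k$, then $h_S(k)$ is also the dimension of the span of $\{v_k(p):p\in S\}$.
It is monotone in $S$ and $k$, subadditive in $S$, at most $\binom{k+D}{D}\leq(k+1)^D$, and equal to $|S|$ for large $k$.

\begin{definition}
A finite set $Q\subset\C^D$ is \emph{$\lambda$-sparse in degree $k$} if $|T|<\lambda h_T(k)$ for every nonempty $T\subset Q$.
\end{definition}

This property passes to subsets, and it implies $|Q|\leq\lambda h_Q(k)\leq\lambda(k+1)^D$.

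\subsection{Hilbert functions}

The following growth estimate is a weak form of a theorem of Macaulay \cite{Mac}.

\begin{lemma}\label{lem:growth}
For finite $S\subset\C^D$ and $k'\geq k\geq1$ we have $h_S(k')\leq(k'/k)^Dh_S(k)$.
\end{lemma}
\begin{proof}
Order the monomials by degree, and lexicographically within each degree.
Call a monomial \emph{standard} if, as a function on $S$, it is not a linear combination of earlier ones.
The set $\Delta_k$ of standard monomials of degree at most $k$ has size $h_S(k)$, and divisors of standard monomials are standard.
Let each $x^\alpha\in\Delta_k$ send weight $\alpha_i$ to $x^\alpha/x_i$ for each $i$, and weight $k-|\alpha|$ to itself.
Each monomial sends total weight $k$, and only elements of $\Delta_{k-1}$ receive positive weight.
A monomial $x^\beta\in\Delta_{k-1}$ receives at most $\sum_i(\beta_i+1)+k-|\beta|=k+D$.
Therefore, for $k\geq2$,
$$h_S(k)\leq\left(1+\frac Dk\right)h_S(k-1)\leq\left(\frac k{k-1}\right)^Dh_S(k-1).$$
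The lemma follows by multiplying these inequalities.
\end{proof}

Next we split a set into a dense part and a sparse part, as is customary in matroid theory.
Property (c) will serve as a substitute for B\'ezout's inequality.

\begin{lemma}\label{lem:core}
Let $S\subset\C^D$ be finite, $k\geq1$, and $\mu>0$. There is a set $F\subset S$ such that
\begin{itemize}
\item[(a)] $|F|\geq\mu h_F(k)$ and $|F|\geq|S|-\mu h_S(k)$;
\item[(b)] $S\setminus F$ is $\mu$-sparse in degree $k$;
\item[(c)] every hypersurface $H$ of degree at most $d$ satisfies
$$h_{F\cap H}(k)\leq2^D\frac dk\,h_F(k)+\frac{|F\cap H|}{\mu}.$$
\end{itemize}
\end{lemma}
\begin{proof}
Among the sets $F\subset S$ that maximize $|F|-\mu h_F(k)$, take a largest one.
Comparing $F$ with $\emptyset$ and $S$ gives (a).
For nonempty $T\subset S\setminus F$, comparing $F$ with $F\cup T$ gives $|T|<\mu(h_{F\cup T}(k)-h_F(k))\leq\mu h_T(k)$, which is (b).

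Since (c) is trivial for $d>k$, assume $d\leq k$, and write $H=Z(f)$.
Consider the functions on $F$ given by polynomials of degree at most $k+d$, and restrict them to $F\cap H$.
The image has dimension at least $h_{F\cap H}(k)$.
The kernel contains the products $fg$ with $\deg g\leq k$, which form a space of dimension $h_{F\setminus H}(k)$. Thus
$$h_{F\cap H}(k)\leq\big(h_F(k+d)-h_F(k)\big)+\big(h_F(k)-h_{F\setminus H}(k)\big).$$
By Lemma \ref{lem:growth}, the first difference is at most $((1+d/k)^D-1)h_F(k)\leq2^D(d/k)h_F(k)$.
Comparing $F$ with $F\setminus H$ shows that the second is at most $|F\cap H|/\mu$.
\end{proof}

\subsection{Scaling and rank}

We need a variant of the theorem of Forster \cite{Fo} and Barthe \cite{Ba} on radial isotropic position, and we include the usual variational proof.
Write $\rk T$ for the dimension of the span of $\{v_p:p\in T\}$.

\begin{lemma}[Forster, Barthe]\label{lem:forster}
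Let $(v_p)_{p\in Q}$ be finitely many vectors in $\C^N$, with $|T|<\lambda\rk T$ for all nonempty $T\subset Q$.
Then there are an invertible matrix $L$ and scalars $c_p>0$ such that the $u_p:=c_pLv_p$ are unit vectors and
\begin{equation}\label{eq:frame}
\sum_{p\in Q}|\langle u_p,w\rangle|^2\leq\lambda\quad\text{for every unit vector }w\in\C^N.
\end{equation}
\end{lemma}
\begin{proof}
Fix $\lambda_0<\lambda$ with $|T|\leq\lambda_0\rk T$ for all $T\subset Q$. For $t\in\R^Q$ set
$$G(t):=\mathrm{Id}+\sum_pe^{t_p}v_pv_p^*,\qquad\Phi(t):=\log\det G(t)-\frac1\lambda\sum_pt_p.$$
By the Cauchy-Binet formula, $\det G(t)=\sum_Tg_T\exp(\sum_{p\in T}t_p)$.
Here $T$ ranges over the subsets of $Q$ whose vectors are independent, and $g_T>0$ is their Gram determinant (with $g_\emptyset=1$).

Go through the indices with $t_p>0$ in decreasing order of $t_p$, and keep $p$ if $v_p$ is independent of the vectors kept so far.
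For every $\tau\geq0$, the resulting set $T$ has exactly $\rk Q_\tau$ elements in $Q_\tau:=\{p:t_p>\tau\}$.
Writing $t_p^\pm:=\max\{\pm t_p,0\}$, we get
$$\sum_{p\in T}t_p=\int_0^\infty\rk Q_\tau\,d\tau\geq\frac1{\lambda_0}\int_0^\infty|Q_\tau|\,d\tau=\frac1{\lambda_0}\sum_pt_p^+.$$
Consequently,
$$\Phi(t)\geq\left(\frac1{\lambda_0}-\frac1\lambda\right)\sum_pt_p^++\frac1\lambda\sum_pt_p^-+\min_T\log g_T,$$
so $\Phi$ attains a minimum.
There its partial derivatives vanish, which means that $e^{t_p}v_p^*G^{-1}v_p=1/\lambda$ for all $p$.
So the $u_p:=(\lambda e^{t_p})^{1/2}G^{-1/2}v_p$ are unit vectors, and $\sum_pu_pu_p^*=\lambda(\mathrm{Id}-G^{-1})$.
This implies \eqref{eq:frame}, since $G$ is positive definite.
\end{proof}

The last tool is standard; see Alon \cite{Al}, where it is also combined with tensor powers.

\begin{lemma}\label{lem:rank}
If unit vectors $w_1,\ldots,w_x$ span a space of dimension at most $h$, then $\sum_{i,j}|\langle w_i,w_j\rangle|^2\geq x^2/h$.
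\end{lemma}
\begin{proof}
The Gram matrix has at most $h$ nonzero eigenvalues, their sum is $x$, and the sum of their squares is the left-hand side. Apply Cauchy-Schwarz.
\end{proof}

\section{Partitioning in \texorpdfstring{$\C^D$}{complex space}}\label{sec:main}

In this section, implied constants depend only on $D$.
The basic step removes clusters from a sparse set until what remains is sparse in half the degree.

\begin{lemma}\label{lem:clusters}
There is a constant $c=c(D)>0$ with the following property.
If $k\geq1$ and $Q\subset\C^D$ is $\lambda$-sparse in degree $2k$, then there is a (possibly empty) family of disjoint sets $B_i\subset Q$ such that
\begin{itemize}
\item[(a)] $c\lambda\leq|B_i|\leq2\lambda$ for each $i$;
\item[(b)] every $T\subset Q$ meets $O(h_T(k))$ of the sets $B_i$;
\item[(c)] $Q\setminus\bigcup_iB_i$ is $(\lambda/2)$-sparse in degree $k$.
\end{itemize}
\end{lemma}
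\begin{proof}
Apply Lemma \ref{lem:forster} to the vectors $v_{2k}(p)$, $p\in Q$, and set $K(p,q):=|\langle u_p,u_q\rangle|^2\in[0,1]$.
By \eqref{eq:frame} we have $\sum_{q\in Q}K(p,q)\leq\lambda$ for each $p$.
Fix an integer $t=t(D)\geq1$ so large that $c:=\frac14(2t)^{-D}$ satisfies $(3/4)^{t-1}\leq c$.

\paragraph{Finding a cluster.}
Suppose that $S\subset Q$ is nonempty and $|S|\geq(\lambda/2)h_S(k)$.
The coordinates of $c_p^{-t}u_p^{\otimes t}$ are polynomials in $p$ of degree at most $2tk$.
So by Lemma \ref{lem:growth}, the unit vectors $u_p^{\otimes t}$ with $p\in S$ span a space of dimension at most
$$h_S(2tk)\leq(2t)^Dh_S(k)\leq\frac{|S|}{2c\lambda}.$$
Lemma \ref{lem:rank} gives $\sum_{p,q\in S}K(p,q)^t\geq2c\lambda|S|$, so some $p\in S$ has $\sum_{q\in S}K(p,q)^t\geq2c\lambda$.
The terms with $K(p,q)<3/4$ contribute at most $(3/4)^{t-1}\lambda\leq c\lambda$ to this sum. Hence
$$B:=\{q\in S:K(p,q)\geq3/4\}$$
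has at least $c\lambda$ elements, and it has at most $4\lambda/3$ elements because $\sum_qK(p,q)\leq\lambda$.
For $q,q'\in B$, splitting $u_q$ and $u_{q'}$ into components parallel and orthogonal to $u_p$ shows that
\begin{equation}\label{eq:close}
|\langle u_q,u_{q'}\rangle|\geq\tfrac34-\tfrac14=\tfrac12.
\end{equation}
We remove such clusters $B$ one at a time, keeping the same vectors $u_p$, as long as the remaining points contain a set $S$ as above.
This gives (a) and (c).

\paragraph{Intersections.}
Given $T\subset Q$, let $\pi$ be the orthogonal projection onto the span of $\{u_p:p\in T\}$, which has dimension $h_T(2k)$.
Summing \eqref{eq:frame} over an orthonormal basis of this span gives
$$\sum_{q\in Q}\|\pi u_q\|^2\leq\lambda h_T(2k)\leq2^D\lambda h_T(k).$$
If $B_i$ meets $T$, then \eqref{eq:close} gives $\|\pi u_q\|\geq1/2$ for all $q\in B_i$, so $B_i$ contributes at least $c\lambda/4$ to the left-hand side.
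This proves (b).
\end{proof}

We can now prove the main partitioning theorem.
It has no exceptional set, and its last term cannot be avoided, since that many parts are needed just to hold the points of $\CP\cap H$.

\begin{theorem}\label{thm:partition}
Let $\CP$ be a set of $m$ points in $\C^D$, and let $1\leq r\leq m^{1/D}$.
Then $\CP$ can be partitioned into $O(r^D)$ parts of size $O(m/r^D)$ such that, for all $d$, every hypersurface $H$ of degree at most $d$ meets
$$O\left(dr^{D-1}+\frac{r^D}{m}|\CP\cap H|\right)$$
of the parts.
\end{theorem}
\begin{proof}
Set $\lambda:=2m/r^D\geq2$.
We construct the parts in rounds, writing $Q$ for the set of points that have not yet been assigned to a part.
Once $Q$ is $\lambda$-sparse in degree $1$, it has $O(\lambda)$ points, and we make it the last part.

\paragraph{One round.}
Suppose that $Q$ is not $\lambda$-sparse in degree $1$.
Since $\lambda>1$, it is $\lambda$-sparse in all large degrees, so there is a largest $k\in\{1,2,4,\ldots\}$ for which it is not $\lambda$-sparse in degree $k$.
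We call $k$ the degree of the round.
Choose a nonempty $S\subset Q$ with $|S|\geq\lambda h_S(k)$.
As $Q$ is $\lambda$-sparse in degree $2k$, so is $S$, and we can apply Lemma \ref{lem:clusters} to $S$.
The resulting sets $B_i$ miss at most $(\lambda/2)h_S(k)\leq|S|/2$ points of $S$.

Next apply Lemma \ref{lem:core} to $\bigcup_iB_i$, with degree $k$ and $\mu:=\lambda/4$.
We obtain a set $F$ with
$$|F|\geq|S|/2-(\lambda/4)h_S(k)\geq|S|/4,$$
and therefore $h_F(k)\leq h_S(k)\leq4|F|/\lambda$.
We take the nonempty sets $B_i\cap F$ as parts and remove $F$ from $Q$.
These parts have size at most $2\lambda$, and their number is at most $|S|/(c\lambda)=O(|F|/\lambda)$.
By Lemma \ref{lem:clusters}(b) with $T=F\cap H$ and by Lemma \ref{lem:core}(c), the number of them that meet $H$ is
\begin{equation}\label{eq:round}
O(h_{F\cap H}(k))=O\left(\frac dk\cdot\frac{|F|}\lambda+\frac{|F\cap H|}\lambda\right).
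\end{equation}

\paragraph{Summing over the rounds.}
The sets $F$ from different rounds are nonempty and disjoint, so the process ends, with $O(m/\lambda)+1=O(r^D)$ parts.
Let $m_k$ be the total number of points removed in rounds of degree $k$.
At the start of the first such round, $Q$ is $\lambda$-sparse in degree $2k$, so $m_k\leq\lambda(3k)^D$.
Summing over powers of two and using $D\geq2$, we get
$$\sum_k\frac{m_k}{\lambda k}\leq\sum_{k\leq r}3^Dk^{D-1}+\frac{m}{\lambda r}=O(r^{D-1}).$$
So the sum of \eqref{eq:round} over all rounds is $O(dr^{D-1}+|\CP\cap H|/\lambda)$, and the last part adds at most one.
\end{proof}

There is also a version in the form of Guth and Katz, which sets aside the points on one hypersurface and then controls varieties of every positive dimension.

\begin{theorem}\label{thm:GK}
Let $\CP$ be a set of $m$ points in $\C^D$, and let $1\leq r\leq m^{1/D}$.
There are a nonzero polynomial $f$ of degree $O(r)$ and a partition of $\CP\setminus Z(f)$ into $O(r^D)$ parts of size $O(m/r^D)$, such that every variety of pure dimension $j\geq1$ and degree $d$ meets $O(dr^j)$ of the parts.
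\end{theorem}
\begin{proof}
Let $R$ be the power of two with $r\leq R<2r$, and set $\lambda:=D!\,m/R^D$.
Lemma \ref{lem:core}, applied to $\CP$ with degree $R$ and $\mu:=\lambda$, gives a set $F$ with $h_F(R)\leq m/\lambda<\binom{R+D}D$.
So some nonzero $f$ of degree at most $R$ vanishes on $F$, and $\CP\setminus Z(f)$ is $\lambda$-sparse in degree $R$.
Apply Lemma \ref{lem:clusters} with $k=R/2,R/4,\ldots,1$, each time to the points that are left over.
The final remainder has $O(\lambda)$ points and forms one more part.
The claims on the number and size of the parts follow from Lemma \ref{lem:clusters}(a).
By Chardin's bound \cite{Ch}, every finite subset $T$ of a variety of pure dimension $j$ and degree $d$ has $h_T(k)\leq d\binom{k+j}j$.
Hence such a variety meets at most $1+\sum_kO(dk^j)=O(dr^j)$ parts.
\end{proof}

\section{Corollaries for hypersurfaces in \texorpdfstring{$\C^D$}{complex space}}\label{sec:hyper}

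Theorem \ref{thm:partition} turns a weak bound on each part into a strong bound on the whole set.
Let $\CH$ be a multiset of $n$ hypersurfaces of degree at most $d$, and for $B\subset\CP$ let $n_B$ be the number of them that meet $B$.

\begin{lemma}\label{lem:count}
Let $\CP$ be a set of $m$ points in $\C^D$, and suppose that
$$|I(B,\CH)|\leq\kappa\,(n_B+M|B|^s)\quad\text{for all }B\subset\CP.$$
Then, with $\alpha:=(D-1)/(Ds-1)$,
$$|I(\CP,\CH)|=O_{D,s,\kappa}\left((Mm^s)^\alpha(dn)^{1-\alpha}+Mm+n\right).$$
\end{lemma}
\begin{proof}
Write $I:=|I(\CP,\CH)|=\sum_{H\in\CH}|\CP\cap H|$.
Summing the hypothesis over the parts from Theorem \ref{thm:partition} gives, for $1\leq r\leq m^{1/D}$,
$$I\leq C\left(dnr^{D-1}+\frac{r^D}mI+Mm^sr^{D-Ds}\right),$$
where $C\geq1$ depends only on $D,s,\kappa$. Set
$$r_0:=\left(\frac{Mm^s}{dn}\right)^{1/(Ds-1)},\qquad r_1:=\left(\frac m{2C}\right)^{1/D}.$$
Then the first term of the claimed bound equals $dnr_0^{D-1}=Mm^sr_0^{D-Ds}$.

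If $r_1<1$, then $I\leq mn=O(n)$.
If $r_0<1$, then the hypothesis with $B=\CP$ suffices, because $Mm^s\leq Mm^sr_0^{D-Ds}$.
Otherwise we take $r:=\min\{r_0,r_1\}$.
The term $Cr^DI/m$ is then at most $I/2$, so
$$I\leq2C\left(dnr_0^{D-1}+Mm^sr_0^{D-Ds}+Mm^sr_1^{D-Ds}\right).$$
The last term is $O(Mm)$.
\end{proof}

The next theorem is the complex analogue of a bound that Walsh \cite{Wa} proved in $\R^D$.

\begin{theorem}\label{thm:hyper}
Let $\CP$ be a set of $m$ points in $\C^D$, and let $\CH$ be a multiset of $n$ hypersurfaces of degree at most $d$.
If no $s$ points of $\CP$ lie together on more than $M$ members of $\CH$, then
$$|I(\CP,\CH)|=O_{D,s}\left(M^{\frac{D-1}{Ds-1}}m^{\frac{(D-1)s}{Ds-1}}(dn)^{\frac{D(s-1)}{Ds-1}}+Mm+n\right).$$
\end{theorem}
\begin{proof}
Every integer $x\geq0$ satisfies $x\leq s-1+\binom xs$.
Applying this to $x=|B\cap H|$ for each $H$ that meets $B$ gives
\begin{equation}\label{eq:weak}
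|I(B,\CH)|\leq(s-1)n_B+M|B|^s,
\end{equation}
so Lemma \ref{lem:count} applies.
\end{proof}

The same bound holds for varieties defined by several polynomials of degree at most $d$, because a generic linear combination of these polynomials has the same zeros in $\CP$.
It also holds over any field of characteristic zero, because the coordinates and coefficients generate a subfield that embeds in $\C$.

\section{Corollaries for curves in \texorpdfstring{$\C^2$}{the complex plane}}\label{sec:curves}

The case $D=2$ of Theorem \ref{thm:hyper} is the complex Pach-Sharir theorem, and the case $D=s=2$ is Theorem \ref{thm:mainintro}.

\begin{corollary}\label{cor:PS}
Let $\CP$ be a set of $m$ points in $\C^2$, and let $\CC$ be a multiset of $n$ curves of degree at most $d$.
If no $s$ points of $\CP$ lie together on more than $M$ curves of $\CC$, then
\begin{equation}\label{eq:curves}
|I(\CP,\CC)|=O_s\left(M^{\frac1{2s-1}}m^{\frac s{2s-1}}(dn)^{\frac{2s-2}{2s-1}}+Mm+n\right).
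\end{equation}
\end{corollary}

As in \cite[Section 6]{SdZ}, when the curves have no common components it is enough to impose the condition on a subgraph of the incidence graph.

\begin{corollary}\label{cor:subgraph}
Let $\CP$ be a set of $m$ points in $\C^2$, and let $\CC$ be a set of $n$ curves of degree at most $d$, no two sharing a component.
Let $J\subset I(\CP,\CC)$ be a subgraph in which any $s$ points have at most $M$ common neighbors.
Then $|J|$ satisfies the bound \eqref{eq:curves}.
\end{corollary}
\begin{proof}
The inequality \eqref{eq:weak} holds for the edges of $J$, with the same proof.
Set $r_0:=(Mm^s/(dn))^{1/(2s-1)}$.
If $r_0<1$, then \eqref{eq:weak} with $B=\CP$ suffices.
Otherwise, apply Theorem \ref{thm:GK} with $r:=\min\{r_0,m^{1/2}\}$.
Summing \eqref{eq:weak} over the parts shows that the points outside $Z(f)$ have $O_s(dnr+Mm^sr^{2-2s})$ edges, which is within the bound.

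Now consider incidences $(p,C)$ with $p\in Z(f)$.
By B\'ezout's inequality, each $C$ has $O(dr)$ points that lie on an irreducible component of $C$ and on a different irreducible component of $Z(f)$.
For every other incidence, each component of $Z(f)$ through $p$ is a component of $C$, so $p$ determines $C$.
Hence the points on $Z(f)$ have $O(dnr+m)$ incidences.
\end{proof}

\section{Sharpness}\label{sec:sharp}

Under the hypothesis of Theorem \ref{thm:mainintro}, the K\H ov\'ari-S\'os-Tur\'an theorem gives the bound $O(M^{1/2}mn^{1/2}+n)$, which is the better one for very large $d$.
We show that the smaller of the two bounds is attained, using random unions of lines from Erd\H os's grid construction.
(For $n\leq M$ the maximum is trivially $mn$ when $d\geq2$.)

\begin{theorem}\label{thm:sharp}
Let $d\geq2$ and $n\geq M\geq6$, and assume that $M\geq\log_2d$ or $Mm^2\geq d^{13}n$.
Then the maximum number of incidences in Theorem \ref{thm:mainintro} is $\Theta(X+Mm+n)$, with absolute constants, where
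$$X:=\min\left\{d^{2/3}M^{1/3}m^{2/3}n^{2/3},\ M^{1/2}mn^{1/2}\right\}.$$
\end{theorem}
\begin{proof}
Only the lower bound remains.
It suffices to use at most $m$ points and a multiset of $n$ (possibly empty) unions of at most $d-1$ lines.
Indeed, we can make the curves distinct by adding to each its own line that avoids the points, and we can then add points that avoid the curves.
Taking $M$ copies of a line with $m$ points gives $Mm$ incidences, and taking $n$ lines through a single point gives $n$.
So we may assume that $X\geq Mm$ and $X\geq\delta^{-1/2}n$, where $\delta>0$ is a small absolute constant.
The implied constants below do not depend on $\delta$.

\paragraph{Parameters.}
With $Y:=Mm^2/n$ we have $X=n\min\{(d^2Y)^{1/3},Y^{1/2}\}$, and our assumptions give $1/\delta\leq Y\leq m^2$ and $Y/d\leq m^{3/2}$. Set
$$b:=\min\{d-1,\lfloor(\delta Y)^{1/4}\rfloor\},\qquad a:=(\delta Y/b)^{1/3}.$$
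Using $b\geq\frac12\min\{d,(\delta Y)^{1/4}\}$, we find that
$$1\leq b\leq a\leq2\delta^{1/4}m^{1/2},\qquad nba^3=\delta Mm^2,\qquad nab\geq\tfrac12\delta^{1/2}X.$$
Each curve will consist of at most $b$ lines with about $a$ points each.

\paragraph{Random lines.}
Let $N:=\lfloor m^{1/2}\rfloor$, $\CP:=\{1,\ldots,N\}^2$, and $w:=\lfloor N/(4a)\rfloor\geq1$.
A random line is obtained by choosing, uniformly and independently, a base point in $\{1,\ldots,\lceil N/2\rceil\}^2$ and a direction $(u,v)$ among the $\Omega(w^2)$ coprime pairs with $w\leq u\leq2w$ and $1\leq v\leq u$.
Any line with such a direction has at most $N/w+1\leq9a$ points of $\CP$, and the random line has at least $a/2$.
It therefore contains a given point of $\CP$ with probability $O(a/m)$, and it equals a given line with probability $O(w^{-2}a/m)=O(a^3/m^2)$.

Choose independent random lines $\ell_{ij}$ for $1\leq i\leq n$ and $1\leq j\leq b$, and let $C_i:=\bigcup_j\ell_{ij}$.
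Say that $C_i$ \emph{splits} two points $p,q$ if $p\in\ell_{ij}$ and $q\in\ell_{ij'}$ for some $j\neq j'$.
With $\mu:=\lfloor M/2\rfloor\geq\max\{3,M/3\}$, call $\ell_{ij}$ \emph{bad} if
\begin{itemize}
\item[(i)] it is contained in $C_{i'}$ for at least $\mu$ indices $i'\neq i$, or
\item[(ii)] some distinct $p\in\CP\cap\ell_{ij}$ and $q\in\CP\cap C_i$ are split by $C_{i'}$ for at least $\mu$ indices $i'\neq i$.
\end{itemize}
Delete all bad lines.
Afterwards, for any two points of $\CP$, at most $\mu$ curves contain the line through them and at most $\mu$ curves split them.
So at most $M$ curves contain both.

\paragraph{Counting.}
Condition on the lines of $C_i$.
The expected number of indices in (i) is $O(nba^3/m^2)=O(\delta M)$, so (i) has probability $O(\delta)$.
In (ii) there are at most $81a^2b$ pairs $(p,q)$.
The other curves split a given pair independently, each with probability $O(b^2a^2/m^2)=O(\delta Mb/(an))$.
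Since $\binom n\mu\leq(3n/\mu)^\mu$, there is an absolute constant $C$ such that (ii) has probability at most
$$81a^2b\left(\frac{C\delta b}a\right)^\mu\leq81\,\frac{b^4}a\,(C\delta)^\mu.$$
If $M\geq\log_2d$, then $b^4/a\leq b^3\leq2^{9\mu}$.
If $Y\geq d^{13}$, then $b^4/a\leq\delta^{-1/3}$.
In both cases, for small $\delta$, each line is bad with probability at most $1/2$.

For $j\neq j'$, the expected size of $\CP\cap\ell_{ij}\cap\ell_{ij'}$ is $O(a^2/m)$.
So the expected number of points of $\CP$ on $C_i$ after the deletion is at least
$$ab/4-O(b^2a^2/m)\geq ab\left(1/4-O(\delta^{1/2})\right)\geq ab/8.$$
Hence some outcome has at least $nab/8\geq\delta^{1/2}X/16$ incidences.
\end{proof}

The main example is a square grid, so the first term of Theorem \ref{thm:warmup} cannot be improved either.
Some restriction on $M$ is needed in Theorem \ref{thm:sharp}, since for $M=1$ there are $O(nm^{1/2}+m)$ incidences regardless of $d$.
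We have not determined the exact order in the excluded cases.

\section{Applications}\label{sec:applications}

\paragraph{Complex circles.}
The circles $(x-a)^2+(y-b)^2=c$ with $c\neq0$ form a three-parameter family, and two of them share at most two points of $\C^2$.
By Corollary \ref{cor:PS} with $s=3$, any $m$ points and $n$ distinct circles in $\C^2$ have $O(m^{3/5}n^{4/5}+m+n)$ incidences, however many tangencies occur.

\paragraph{Zarankiewicz-type problems.}
Fox, Pach, Sheffer, Suk, and Zahl \cite{FPSSZ} bounded the number of edges of a $K_{t,t}$-free semialgebraic graph in $\R^D\times\R^E$, and Tidor and Yu \cite{TY} removed an $\varepsilon$ from their exponent.
For a complex variety, these results have to be applied with the real dimensions $2D$ and $2E$.
We show that the complex dimensions can be used instead.
The case $D=E=2$ is due to Le \cite{Le}.

\begin{theorem}
Let $D,E\geq2$, and let $V\subset\C^D\times\C^E$ be defined by polynomials of degree at most $d$.
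Let $\CP\subset\C^D$ and $\CQ\subset\C^E$ have sizes $m$ and $n$.
If the bipartite graph $V\cap(\CP\times\CQ)$ contains no $K_{t,t}$, then
$$|V\cap(\CP\times\CQ)|=O_{D,E,d,t}\left(m^{\frac{(D-1)E}{DE-1}}n^{\frac{D(E-1)}{DE-1}}+m+n\right).$$
\end{theorem}
\begin{proof}
Passing to a generic linear combination of the polynomials, we may assume that $V=Z(g)$.
Let $\CH$ be the multiset of hypersurfaces $Z(g(\cdot,q))$ with $q\in\CQ$.
By \cite{RBG}, any $z$ polynomials of degree at most $d$ in $E$ variables have at most $\binom{zd+E}E$ zero patterns.
So the members of $\CH$ cut out $O(z^E)$ different subsets of any $z$ points of $\CP$.
By \cite[Theorem 2.1]{FPSSZ}, a $K_{t,t}$-free incidence graph between $m'$ points and $n'$ sets with this property has $O(m'(n')^{1-1/E}+n')$ edges.
Thus, for every $B\subset\CP$,
$$|I(B,\CH)|=O\left(|B|n_B^{1-1/E}+n_B\right)=O\left(n_B+|B|^E\right),$$
and we can apply Lemma \ref{lem:count} with $s=E$ and $M=1$.
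\end{proof}

\end{document}
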